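\documentclass{amsart}

\usepackage{amsmath,amssymb,amsfonts}
\usepackage{mathtools}
\usepackage[hidelinks]{hyperref}
\title[Kuznecov formulas with power saving]
{KUZNECOV FORMULAS WITH POWER SAVING FOR ALMOST EVERY METRIC}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}

\newcommand{\vol}{\operatorname{vol}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]


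\begin{document}
\begin{abstract}
On a closed Riemannian manifold of dimension $d\geq2$, the Kuznecov sum of
a submanifold $H$ of codimension $n$ satisfies
$$
\sum_{\lambda_j\leq\lambda}\left|\int_H e_j\,dV_H\right|^2
=(2\pi)^{-n}\vol(B^n)\vol(H)\lambda^n+O(\lambda^{n-1}).
$$
When $H$ is a point, this is the local Weyl law. For typical metrics, the
known improvements of these remainders are at most logarithmic. We gain a
power of $\lambda$. For every sufficiently large $k$ there is $\delta>0$
such that almost every $C^k$ metric, in every conformal class, has remainder
$$
O(\lambda^{n-1-\delta})
$$
for all smooth $H$ simultaneously, and uniformly over points. This gives
power savings for the Weyl remainder, for sup norms of eigenfunctions, and
for period integrals. For every smooth domain $\Omega$, the same metrics
satisfy
$$
\sum_{\lambda_j\leq\lambda}\left|\int_\Omega e_j\,dV_g\right|^2
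=\vol(\Omega)-\frac{\vol(\partial\Omega)}{\pi\lambda}
+O(\lambda^{-2-\delta}).
$$
For almost every $C^\infty$ metric, we save any prescribed factor
$\lambda^{o(1)}$. No assumption is made on the curvature or on the geodesic
flow.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:introduction}

Throughout the paper, $M$ denotes a closed connected smooth manifold of
dimension $d\geq2$. A Riemannian metric $g$ on $M$ determines frequencies
$0=\lambda_0<\lambda_1\leq\cdots$ and real orthonormal eigenfunctions
$e_j$, with $-\Delta_ge_j=\lambda_j^2e_j$. The Kuznecov sum of a
distribution $\mu$ is
\[
N_\mu(\lambda):=\sum_{\lambda_j\leq\lambda}|\mu(e_j)|^2 .
\]
If $\mu$ is integration over a closed submanifold $H$ of codimension $n$,
Zelditch's formula \cite{Zelditch1992} reads
\begin{equation}
\label{eq:zelditch}
N_\mu(\lambda)=(2\pi)^{-n}\vol(B^n)\vol(H)\lambda^n+O(\lambda^{n-1}).
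\end{equation}
For a single point, \eqref{eq:zelditch} is the local Weyl law of
Avakumovi\'c \cite{Avakumovic1956} and H\"ormander \cite{Hormander1968}.
The remainder controls the jumps of $N_\mu$, so it also yields the standard
bounds
\[
\|e_j\|_{L^\infty}=O\bigl(\lambda_j^{(d-1)/2}\bigr),
\qquad
\int_He_j\,dV_H=O\bigl(\lambda_j^{(n-1)/2}\bigr).
\]
All of these estimates are attained on the round sphere.

Hu and Xi \cite{HuXi2026} recently studied the sum $N_\Omega$ associated
with $\mu=\mathbf 1_\Omega\,dV_g$, where $\Omega$ is a domain. They
identified its second term for a class of fractal boundaries. For
Lipschitz domains, and more generally for finite perimeter, their formula is
\begin{equation}
\label{eq:hu-xi}
N_\Omega(\lambda)=\vol(\Omega)-\frac1\pi\vol(\partial\Omega)\lambda^{-1}
+o(\lambda^{-1}).
\end{equation}
The explicit terms in \eqref{eq:zelditch} and \eqref{eq:hu-xi} are produced
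by waves that have travelled for a very short time. The remainders contain
the echoes, that is, the waves that leave the source and later return to it.
Wyman and Xi \cite{WymanXi2023} made this precise for
\eqref{eq:zelditch}.

On a typical manifold the echoes should interfere destructively, and the
remainders should be smaller by a power of $\lambda$. To save a factor $T$,
however, one has to understand waves of frequency $\lambda$ up to time $T$.
Geometric optics is in general available only for $T\lesssim\log\lambda$,
and the known improvements for typical metrics stop there (see
Remark \ref{rem:earlier-work}). In this paper we pass this logarithmic
barrier for almost every metric. The proof follows geodesics only for a
short fixed time.

\subsection*{Notation}

We fix a smooth reference metric $g_0$, which is used to define $C^k$ norms
and the balls $B(y,r)$. Eigenfunctions, volumes and normal derivatives refer
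to the metric $g$ under discussion, and $P:=\sqrt{-\Delta_g}$. The unit ball
of $\R^n$ is $B^n$. Submanifolds are closed and embedded, and a point has
volume one. We abbreviate $\|u\|_{L^2(U)}$ to $\|u\|_U$ and
$\|u\|_{L^2(M)}$ to $\|u\|$. The integer $K=K(d)\geq d+2$ is the number of
derivatives of the metric used in Proposition \ref{prop:local}.

\subsection{Main results}

The words ``almost every'' refer to a Gaussian conformal factor.

\begin{definition}[Admissible random function]
\label{def:admissible}
Let $m\geq K$ be an integer. A centered Gaussian random element $\phi$ of
$C^K(M)$ is \emph{admissible of order $m$} if $C^m(M)$ is continuously
contained in its Cameron--Martin space.
\end{definition}

We refer to \cite{Bogachev1998} for Gaussian measures. The basic example,
of a type studied in \cite{CJW2014}, is
\begin{equation}
\label{eq:example}
\phi=\varepsilon\sum_{j\geq0}\xi_j\,(1-\Delta_{g_0})^{-m/2}\varphi_j .
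\end{equation}
Here $\varepsilon>0$, the $\xi_j$ are independent standard Gaussians, and
$\{\varphi_j\}$ is an orthonormal eigenbasis for $g_0$. The Cameron--Martin
space is $H^m(M)$. If $k\geq K$ and $m=k+d+1$, then $\phi\in C^k(M)$ almost
surely, and $\phi$ is admissible of order $m$.

\begin{theorem}[Power saving in the Kuznecov formula]
\label{thm:main}
Let $g_*$ be any $C^K$ metric on $M$, let $\phi$ be admissible of order
$m$, and set
\[
g:=e^{2\phi}g_*,\qquad \delta:=\frac1{200(m+1)} .
\]
With probability one, all of the following hold as $\lambda\to\infty$.
\begin{enumerate}
\item[(i)] Uniformly in $x\in M$,
\[
\sum_{\lambda_j\leq\lambda}|e_j(x)|^2
=(2\pi)^{-d}\vol(B^d)\lambda^d+O\bigl(\lambda^{d-1-\delta}\bigr).
\]
\item[(ii)] For every smooth submanifold $H$ of codimension $n\geq1$,
\[
\sum_{\lambda_j\leq\lambda}\left|\int_He_j\,dV_H\right|^2
=(2\pi)^{-n}\vol(B^n)\vol(H)\lambda^n+O\bigl(\lambda^{n-1-\delta}\bigr).
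\]
\item[(iii)] For every domain $\Omega\subset M$ with smooth boundary,
\[
N_\Omega(\lambda)=\vol(\Omega)-\frac1\pi\vol(\partial\Omega)\lambda^{-1}
+O\bigl(\lambda^{-2-\delta}\bigr).
\]
\end{enumerate}
\end{theorem}

The metric is sampled once, and the estimates then hold at all frequencies.
The implied constants depend on the sample and on $H$ or $\Omega$, but the
exceptional event does not depend on $H$ or $\Omega$. The metric $g_*$ may
be, for example, the round metric or a hyperbolic metric, and the
perturbation \eqref{eq:example} may be as small as we please in $C^k$.

\begin{corollary}[Eigenvalues and individual eigenfunctions]
\label{cor:individual}
In the setting of Theorem \ref{thm:main}, almost surely
\[
\#\{j:\lambda_j\leq\lambda\}
=(2\pi)^{-d}\vol(B^d)\vol(M)\lambda^d+O\bigl(\lambda^{d-1-\delta}\bigr).
\]
Moreover, for every smooth $H$ of codimension $n$ and every
$q_c<q\leq\infty$, where $q_c=2(d+1)/(d-1)$,
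\[
\int_He_j\,dV_H=O\Bigl(\lambda_j^{\frac{n-1}2-\frac\delta2}\Bigr),
\qquad
\|e_j\|_{L^q}=O\Bigl(\lambda_j^{\frac{d-1}2-\frac dq
-\frac\delta2\left(1-\frac{q_c}q\right)}\Bigr).
\]
\end{corollary}

In particular, on almost every surface the integrals of eigenfunctions over
any smooth closed curve decay like a negative power of the frequency.

\begin{remark}[Prevalence]
\label{rem:prevalence}
Writing $g=g_0(e^Y\cdot,\cdot)$ identifies the $C^k$ metrics with the Banach
space of symmetric $C^k$ endomorphism fields $Y$. Conformal changes become
translations. Since $g_*$ is arbitrary, Theorem \ref{thm:main} says that for
each $k\geq K$ its conclusions hold for a prevalent set of $C^k$ metrics, in
the sense of Hunt, Sauer and Yorke \cite{HSY1992}, with
$\delta=1/(200(k+d+2))$. In particular, they hold on a dense set.
\end{remark}

\begin{remark}[Earlier improvements of the remainder]
\label{rem:earlier-work}
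Duistermaat and Guillemin \cite{DG1975} replaced $O$ by $o$ in Weyl's law
when the periodic geodesics have measure zero. For Baire-generic metrics,
little-oh improvements were obtained by Sogge and Zelditch \cite{SZ2002} for
sup norms, and by Kaloshin, Wyman and Xi \cite{KWX2025} for Kuznecov sums.
Logarithmic gains under curvature or dynamical hypotheses go back to
B\'erard \cite{Berard1977}; see Sogge, Xi and Zhang \cite{SXZ2017} for
periods, and Canzani and Galkowski \cite{CG2023} for a general theory.
Power savings are known in special situations, such as certain flows with
slow growth \cite{Volovoy1990} and Hecke eigenfunctions on arithmetic
surfaces \cite{IS1995}. They are conjectured for periods on hyperbolic
surfaces \cite{Reznikov2015}.

Two results are closest to ours. Canzani and Galkowski \cite{CG2022} proved
that the Weyl remainder improves by a power of $\log\lambda$ for a
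predominant set of metrics of finite smoothness. Predominance is their
analogue of full measure, and it is a different notion from prevalence.
Ingremeau and Vogel \cite{IV2024} obtained a power saving for sup norms in
negative curvature after adding to the Laplacian a random pseudodifferential
operator that depends on the frequency. We are not aware of an earlier power
saving for typical metrics.
\end{remark}

\begin{remark}[The method and its sources]
\label{rem:method}
At frequency $\lambda$ we extract from $\phi$ independent bumps of radius
$r$, a small negative power of $\lambda$. Each bump shifts the phase of the
waves crossing it. We write the echo as a sum of terms, one for each bump.
Giving the height of a bump an imaginary part turns it into an absorber, and
this shows that the corresponding term has mean almost zero in that one
variable. Each term is at most about $r^{(d+1)/2}$, while the total
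influence of the bumps on the echo is at most about $r^{-1}$. The product is
small because $d\geq2$, and a concentration inequality then shows that the
echo is small.

Averaging by a complex shift of a coupling constant comes from the theory of
random Schr\"odinger operators \cite{Lloyd1969,CFS1984}, as does the decay
estimate that accompanies it \cite{CT1973}. Splitting a resolvent into terms
with vanishing partial expectations is reminiscent of fluctuation averaging
for random matrices \cite{EKYY2013}. The concentration inequality is an
instance of Chatterjee's method \cite{Chatterjee2007}.
\end{remark}

\subsection{Smooth metrics}

The exponent in Theorem \ref{thm:main} tends to zero as the smoothness
increases. For $C^\infty$ metrics, we can save any prescribed factor that
grows more slowly than every power.

\begin{theorem}[Kuznecov bounds in the smooth case]
\label{thm:smooth}
Let $\Xi:[1,\infty)\to[1,\infty)$ be nondecreasing, with
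$\Xi(\lambda)=\lambda^{o(1)}$. There is a centered Gaussian random element
$\phi$ of $C^\infty(M)$ with the following property. For every smooth metric
$g_*$ and every fixed smooth $H$ and $\Omega$, the metric $e^{2\phi}g_*$
almost surely satisfies the three formulas of Theorem \ref{thm:main}, with
the factor $\lambda^{-\delta}$ in each remainder replaced by
$1/\Xi(\lambda)$.
\end{theorem}

For example, a prevalent smooth metric has local Weyl remainder
\[
O\bigl(\lambda^{d-1-1/\log\log\lambda}\bigr),
\]
which improves on every power of $\log\lambda$. We do not obtain a fixed
power saving for smooth metrics. Our results also say nothing about any
individual metric, such as a hyperbolic one, or about the fractal boundaries
of \cite{HuXi2026}. We have not tried to optimize $\delta$.

\subsection{Organization of the paper}

Section \ref{sec:local} contains the deterministic estimates, all of which
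involve only short times. Section \ref{sec:tauberian} reduces the remainder
estimate to a comparison of the resolvent at different distances from the
spectrum. Section \ref{sec:random} proves this comparison with high
probability and deduces Theorem \ref{thm:main} and
Corollary \ref{cor:individual}. Theorem \ref{thm:smooth} is proved in
Section \ref{sec:smooth}.

\section{Local estimates for the Kuznecov remainder}
\label{sec:local}

The estimates of this section are standard for smooth metrics. We prove them
because we need uniformity over metrics of finite smoothness.

We treat the three parts of Theorem \ref{thm:main} together. A
\emph{source} on a submanifold $H$ of codimension $n$ is one of the
distributions
\[
\mu(e)=\int_He\,dV_H\quad(\kappa=0),
\qquad
\mu(e)=\int_H\partial_{\mathbf n}e\,dV_H\quad(\kappa=1).
\]
In the second case $n=1$, and $\mathbf n$ is a unit normal field. Set
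$p:=n+2\kappa$ and
\[
E_\mu(t):=N_\mu(t)-c_\mu t^p,
\qquad
c_\mu:=
\begin{cases}
(2\pi)^{-n}\vol(B^n)\vol(H),&\kappa=0,\\
(3\pi)^{-1}\vol(H),&\kappa=1.
\end{cases}
\]

We write $H=\iota(S)$, where $S$ is a fixed closed Riemannian manifold and
$\iota$ is an embedding. If $S$ is disconnected, its components are declared
to be at distance one. We call $H$ \emph{$A$-bounded} if
$\|\iota\|_{C^K}\leq A$ and $\iota$ contracts distances by at most a factor
$A$. We call $g$ $A$-bounded if $\|g\|_{C^K}\leq A$ and $g\geq g_0/A$. In
this section and the next, $g$ and $H$ are $A$-bounded, and constants depend
only on $(M,g_0)$, $S$ and $A$. The frequency $\lambda$ is large, and
\begin{equation}
\label{eq:R-range}
\log\lambda\leq R\leq\lambda^{1/10},\qquad \gamma:=R^2 .
\end{equation}

Fix a real even Schwartz function $\chi$ such that $\chi(1)=1$ and
$\widehat\chi$ is supported in $[-1,1]$. Define
\[
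\psi:=\chi(P/\lambda)\mu,
\qquad
\cG_\eta:=(-\Delta_g-\lambda^2-i\lambda\eta)^{-1}.
\]
By finite propagation speed, $\psi$ is supported within distance $1/\lambda$
of $H$ and depends only on the metric there. Let $\rho$ denote the
$g$-distance to $H$.

\begin{proposition}
\label{prop:local}
If $K=K(d)$ is large enough, then for all $t\geq0$,
\begin{align}
\sum_{|\lambda_j-t|\leq1}|\mu(e_j)|^2&\leq C(1+t)^{p-1},
\label{eq:window}\\
\left|\int_0^tE_\mu(t')\,dt'\right|&\leq C(1+t)^{p-1}\log(2+t).
\label{eq:riesz}
\end{align}
Moreover, on $M\setminus H$,
\begin{equation}
\label{eq:outgoing}
|\cG_\gamma\psi|\leq CR\,\lambda^{(p-3)/2}\rho^{-(n-1)/2}.
\end{equation}
\end{proposition}

The proof uses Hadamard's parametrix \cite[Section 17.4]{Hormander1985},
with the distance to $H$ in place of the distance to a point. Let
$(x',x)\in H\times\R^n$ be local Fermi coordinates, so that $\rho=|x|$. They
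are defined for $\rho<2\tau$, with $\tau>0$ uniform. On even functions of
$\xi\in\R$, let $D:=-d/d(\xi^2)$.

\begin{lemma}[Parametrix]
\label{lem:parametrix}
There is $L=L(d)$ such that, if $K$ is large enough, every even Schwartz
function $F$ with $\widehat F$ supported in $(-\tau,\tau)$ satisfies
\begin{equation}
\label{eq:parametrix}
F(P)\mu=\sum_{k=0}^L\sum_{i=0}^{\kappa}a_{k,i}\,\partial_x^iU_k
+\int\widehat F(t)\cR(t,\cdot)\,dt,
\end{equation}
where
\[
U_k(x):=(2\pi)^{-n}\int_{\R^n}e^{ix\cdot\xi}(D^kF)(|\xi|)\,d\xi .
\]
The functions $a_{k,i}$ and $\cR$ do not depend on $F$ and are bounded in
$C^1$ and $C^3$, respectively. Moreover, $\cR(0,\cdot)=0$, and
$a_{0,\kappa}=(-1)^\kappa$ on $H$.
\end{lemma}

\begin{proof}
First consider the measure $a\,dV_H$, with a density $a$. Let $W_k(t,x)$ be
the inverse Fourier transform in $\R^n$ of $(D^k\cos(t\,\cdot))(|\xi|)$. It
is radial and supported in $|x|\leq|t|$. For $k\geq1$ it has zero Cauchy
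data at $t=0$ and satisfies
\[
(\partial_t^2-\Delta_x)W_k=kW_{k-1},
\qquad
\nabla_xW_k=-\tfrac12xW_{k-1}.
\]
For large $k$, it is a multiple of $|t|(t^2-|x|^2)_+^{k-(n+1)/2}$.

Write $dV_g=\Theta\,dV_H\,dx$. By the Gauss lemma, a radial function $W$
satisfies
\[
\Delta_g(bW)=b\,\Delta_xW
+(2\partial_\rho b+b\,\partial_\rho\log\Theta)\,\partial_\rho W
+W\Delta_gb .
\]
Set $a_0:=a(x')\Theta^{-1/2}$ and
\[
a_k(x',x):=\Theta^{-1/2}\int_0^1\theta^{k-1}
\bigl(\Theta^{1/2}\Delta_ga_{k-1}\bigr)(x',\theta x)\,d\theta .
\]
Then
$(k+\rho\partial_\rho)(\Theta^{1/2}a_k)=\Theta^{1/2}\Delta_ga_{k-1}$, and
hence
\[
(\partial_t^2-\Delta_g)\sum_{k=0}^La_kW_k=-(\Delta_ga_L)W_L,
\qquad |t|<\tau .
\]
Thus $\cos(tP)(a\,dV_H)-\sum a_kW_k$ solves the wave equation with zero
Cauchy data and right side $(\Delta_ga_L)W_L$. Choose $L$ so that
$W_L\in C^{d+6}$. Each step of the recursion loses two derivatives, so we
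can then choose $K$ such that the $a_k$ and the metric are bounded in
$C^{d+8}$. Energy estimates and Sobolev embedding bound the difference in
$C^4$. Integration against $\widehat F/2\pi$ proves the case $\kappa=0$.

If $\kappa=1$, then $\mu$ is the derivative at $\varepsilon=0$ of the
measures $e\mapsto\int_He(x',\varepsilon)\,dV_H$. These live on the parallel
hypersurfaces $\{x=\varepsilon\}$, whose signed distance function is
$x-\varepsilon$. We apply the construction to them and differentiate in
$\varepsilon$, increasing $L$ and $K$ by a fixed amount.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:local}]
Apply $\mu$ to \eqref{eq:parametrix}. Since $U_k$ is even, its odd
derivatives vanish on $H$. We obtain
\begin{equation}
\label{eq:local-trace}
\begin{aligned}
\int F\,dN_\mu
&=pc_\mu\int_0^\infty F\,\xi^{p-1}\,d\xi\\
&\quad+\sum_{(k,i)\neq(0,\kappa)}c_{k,i}
\int_0^\infty(D^kF)\,\xi^{n-1+2i}\,d\xi
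+\int\widehat F\,\cR_1\,dt .
\end{aligned}
\end{equation}
Here the $c_{k,i}$ are bounded, $\cR_1$ is bounded in $C^2$, and
$\cR_1(0)=0$.

Let $\varrho\geq0$ be an even Schwartz function with integral one, positive
on $[-1,1]$, whose Fourier transform is supported in $(-\tau,\tau)$. The
choice $F(\xi)=\varrho(\xi-t)+\varrho(\xi+t)$ gives \eqref{eq:window}.

Next take $F=F_t:=\varrho*\mathbf 1_{[-t,t]}$ with $t\geq1$. Since $\varrho$
is even, the first term in \eqref{eq:local-trace} is
$c_\mu t^p+O(t^{p-2})$. For $k\geq1$, $\xi\geq0$ and every $J$, we have
$|D^kF_t(\xi)|\leq C_Jt^{-k}(1+|\xi-t|)^{-J}$. Every term in the sum is
therefore $O(t^{p-2})$. The last term equals
$2\int\widehat\varrho(t')\sin(tt')\cR_1(t')\,dt'/t'$, which is $O(t^{-1})$
by an integration by parts. Hence
\begin{equation}
\label{eq:smoothed}
\int F_t\,dN_\mu=c_\mu t^p+O(t^{p-2}).
\end{equation}
We conclude as in the Fourier Tauberian theorem of \cite{Safarov2001}. With
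$\Psi(t):=\int_{-\infty}^t\varrho$,
\[
N_\mu(t)-\int F_t\,dN_\mu
=\int\bigl[(\mathbf 1_{[0,\infty)}-\Psi)(t-\xi)+\Psi(-t-\xi)\bigr]
\,dN_\mu(\xi).
\]
The function $\mathbf 1_{[0,\infty)}-\Psi$ is rapidly decreasing and has
integral zero, so it has a rapidly decreasing primitive. By
\eqref{eq:window}, the integral of the last display over $[0,t]$ is
$O((1+t)^{p-1})$. Together with \eqref{eq:smoothed}, this proves
\eqref{eq:riesz}.

For \eqref{eq:outgoing}, take
$F(\xi)=\chi(\xi/\lambda)(\xi^2-\lambda^2-i\lambda\gamma)^{-1}$. Its Fourier
transform is the convolution of $\pi i\zeta^{-1}e^{i\zeta|t|}$, where
$\zeta^2=\lambda^2+i\lambda\gamma$ and $\Im\zeta>0$, with a bump at scale
$1/\lambda$. Thus
\[
|\partial_t^J\widehat F(t)|\leq C_J\lambda^{J-1}e^{-\gamma|t|/3}.
\]
Since $\gamma\geq(\log\lambda)^2$, cutting $\widehat F$ off smoothly to
$(-\tau,\tau)$ changes each Schwartz seminorm of $F$ by
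$O(\lambda^{-\infty})$. By Sobolev embedding, \eqref{eq:parametrix}
therefore holds for $F$ up to a uniform error $O(\lambda^{-1})$, with the
sum omitted where $\rho\geq\tau$. The term containing $\cR$ is also
$O(\lambda^{-1})$. Both errors are acceptable, since $p\geq1$. Finally, for
$\xi\geq0$ and $k\leq L$,
\[
|D^kF(\xi)|\leq
C_J\lambda^{-1}(\gamma+|\xi-\lambda|)^{-1}(1+\xi/\lambda)^{-J}.
\]
Polar coordinates and the decay of the Fourier transform of the sphere give
\[
|\partial_x^iU_k(x)|
\leq C|x|^{-\frac{n-1}2}\int_0^\infty|D^kF|\,(1+\xi)^{\frac{n-1}2+\kappa}
\,d\xi
\leq C|x|^{-\frac{n-1}2}\lambda^{\frac{p-3}2}\log\lambda .
\]
This proves \eqref{eq:outgoing}.
\end{proof}

The last estimate of this section expresses the fact that a wave spends time
$O(r)$ in a ball of radius $r$ on each passage; compare \cite{Sogge2016}.

\begin{lemma}[Local energy bound]
\label{lem:local-energy}
Let $B=B(y,3r)$, where $r\geq\lambda^{-2/3}$ is small, and let
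$R^{-1}\leq\eta\leq\gamma$. As operators on $L^2(M)$,
\[
\|\cG_\eta\|\leq\frac R\lambda,
\qquad
\|\mathbf 1_B\cG_\eta\|\leq\frac{CRr^{1/2}}\lambda,
\qquad
\|\mathbf 1_B\cG_\eta\mathbf 1_B\|\leq\frac{CRr}\lambda .
\]
\end{lemma}

\begin{proof}
The first bound follows from the spectral theorem. Let $w=\cG_\eta F$, and
put
\[
\mathcal E(U):=\int_U\bigl(|\nabla w|^2+\lambda^2|w|^2\bigr),
\qquad
I:=\int_M|F|\bigl(|\nabla w|+\lambda|w|\bigr).
\]
Testing the equation against $\overline w$ and taking real and imaginary
parts gives $\eta\mathcal E(M)\leq3I$. In particular,
$\mathcal E(M)\leq3RI$.

In coordinates $x$ centered at $y$, let $a$ be $(r^2+|x|^2)^{1/2}$
multiplied by a cutoff at a fixed scale. With $2B:=B(y,6r)$,
\[
|\nabla a|\leq C,\quad |\Delta_ga|\leq Cr^{-1},\quad
|\Delta_g^2a|\leq Cr^{-3},\quad
\nabla^2a\geq(cr^{-1}\mathbf 1_{2B}-C)g .
\]
The Morawetz identity reads
\[
\Re\int(F+i\lambda\eta w)
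\bigl(2\nabla a\cdot\nabla\overline w+\overline w\Delta_ga\bigr)
=2\int\nabla^2a(\nabla w,\nabla\overline w)
-\frac12\int|w|^2\Delta_g^2a .
\]
Since $r^{-3}\leq\lambda^2$, it gives
\[
r^{-1}\|\nabla w\|_{2B}^2\leq C\bigl(I+(1+\eta)\mathcal E(M)\bigr)\leq CRI.
\]
Now test the equation against $\theta^2\overline w$, where $\theta$ is a
cutoff equal to one on $B$ and supported in $2B$. This gives
\[
\lambda^2\|w\|_B^2
\leq C\bigl(\|\nabla w\|_{2B}^2+r^{-2}\|w\|^2+\lambda^{-1}I\bigr)\leq CrRI .
\]
Hence $\mathcal E(B)\leq CrRI$. If $F$ is supported in $B$, then
$I\leq2\|F\|\mathcal E(B)^{1/2}$, and the third bound follows. In general,
$I\leq2\|F\|\mathcal E(M)^{1/2}$ implies $I\leq CR\|F\|^2$, and the second
bound follows.
\end{proof}

\section{Resolvents and Kuznecov asymptotics}
\label{sec:tauberian}

We now express the remainder through the normalized matrix element
\begin{equation}
\label{eq:M}
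\cM(\eta):=\lambda^{2-p}\int_M(\cG_\eta\psi)\,\psi\,dV_g .
\end{equation}
Informally, $\cM(\eta)$ records the waves that return to the source within
time $1/\eta$. The difference $\cM(\eta)-\cM(\gamma)$ is thus the echo. The
following proposition is a variant of Pleijel's Tauberian argument
\cite{Pleijel1963}.

\begin{proposition}
\label{prop:tauberian}
Assume \eqref{eq:R-range}, and suppose that
\begin{equation}
\label{eq:no-echo}
|\cM(\eta)-\cM(\gamma)|\leq C_0R^{-3},
\qquad R^{-1}\leq\eta\leq\gamma .
\end{equation}
Then $|E_\mu(\lambda)|\leq C\lambda^{p-1}/R$, where $C$ also depends on
$C_0$.
\end{proposition}

\begin{proof}
Put $w(t):=\chi(t/\lambda)^2$ and $X(t):=(\lambda^2-t^2)/\lambda$. Note that
$|X(t)|\geq|\lambda-t|$ for $t\geq0$. By the spectral theorem,
\[
\lambda^{p-1}\cM(\eta)=\int\frac{-X+i\eta}{X^2+\eta^2}\,w\,dN_\mu .
\]
Define
\[
\Phi(x):=\frac12+\frac1\pi\left(\arctan x+\frac x{1+x^2}\right),
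\qquad
Z(\eta):=\int\Phi(X/\eta)\,w\,dN_\mu .
\]
Since $\Phi'(x)=\frac2\pi(1+x^2)^{-2}$, the function
$\mathbf 1_{[0,\infty)}-\Phi$ is odd away from the origin and is
$O((1+|x|)^{-3})$.

Let $\eta_0:=R^{-1}$. The identity
$\arctan(X/\eta_0)-\arctan(X/\gamma)=\int_{\eta_0}^\gamma
X(X^2+\eta^2)^{-1}d\eta$ gives
\[
Z(\gamma)-Z(\eta_0)=\frac{\lambda^{p-1}}\pi\Re\left[
\int_{\eta_0}^\gamma\bigl(\cM(\eta)-\cM(\gamma)\bigr)d\eta
+\eta_0\bigl(\cM(\eta_0)-\cM(\gamma)\bigr)\right].
\]
By \eqref{eq:no-echo}, this is $O(\lambda^{p-1}/R)$. Next,
\eqref{eq:window} implies $\Im\cM(\gamma)\leq C$. Hence
$\Im\cM(\eta_0)\leq C$ by \eqref{eq:no-echo}, and
\[
\left|\int_{[0,\lambda]}w\,dN_\mu-Z(\eta_0)\right|
\leq C\int\frac{\eta_0^2}{X^2+\eta_0^2}\,w\,dN_\mu
\leq C\lambda^{p-1}/R .
\]
Combining the two estimates, we obtain
\begin{equation}
\label{eq:h-tested}
\int h\,dN_\mu=O(\lambda^{p-1}/R),
\qquad
h:=\bigl(\mathbf 1_{[0,\lambda]}-\Phi(X/\gamma)\bigr)w .
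\end{equation}

We evaluate this integral using $N_\mu=c_\mu t^p+E_\mu$. On the range
$|X|\leq\lambda/2$, we have
$wt^{p-1}\,dt=\frac12\lambda^{p-1}(1+O(|X|/\lambda))\,|dX|$, and the leading
term cancels by oddness. Elsewhere, $|h|\leq C(\gamma/\lambda)^3w$.
Therefore
\[
\int_0^\infty h(t)\,t^{p-1}\,dt=O(\gamma^2\lambda^{p-2})=O(\lambda^{p-1}/R).
\]
At $t=\lambda$, the function $h$ jumps by $-w(\lambda)=-1$, and $h'$ jumps
by $O(1/\lambda)$. At all other points,
\[
|h''(t)|\leq C_J\gamma^{-2}(1+|t-\lambda|/\gamma)^{-2}(1+t/\lambda)^{-J}.
\]
Integrating by parts twice and using \eqref{eq:riesz}, we find
\[
\int h\,dE_\mu=E_\mu(\lambda)+O\bigl(\gamma^{-1}\lambda^{p-1}\log\lambda\bigr).
\]
Since $\gamma\geq R\log\lambda$, the proposition follows from
\eqref{eq:h-tested}.
\end{proof}

\section{Kuznecov asymptotics for random metrics}
\label{sec:random}

This section is the core of the paper. We verify \eqref{eq:no-echo}, outside
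an event of very small probability, for one source and one frequency at a
time.

\subsection{Random bumps}
\label{subsec:bumps}

Let $\Lambda$ be large, and choose parameters
\begin{equation}
\label{eq:parameters}
\begin{gathered}
(\log\Lambda)^2\leq R\leq\Lambda^{1/(200(K+1))},\\
\ell:=R^{-20},\qquad r:=R^{-80},\qquad \sigma:=\frac R{\Lambda r}.
\end{gathered}
\end{equation}
Then \eqref{eq:R-range} holds for $\lambda\in[\Lambda,2\Lambda]$, and
\begin{equation}
\label{eq:small}
\sigma Rr^{-K}\leq\Lambda^{-1/2}.
\end{equation}
Let $\{y_\alpha\}$ be a maximal $r$-separated subset of $M$; it has
$O(r^{-d})$ elements. Partition $M$ into Borel sets
$Q_\alpha\subset B(y_\alpha,r)$. The balls $B_\alpha:=B(y_\alpha,3r)$ have
bounded overlap. Choose smooth functions $0\leq b_\alpha\leq1$, supported in
$B_\alpha$ and equal to one on $B(y_\alpha,2r)$, with
$\|b_\alpha\|_{C^k}\leq C_kr^{-k}$ for all $k$.

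\begin{definition}[Splitting]
\label{def:splitting}
A random element $\phi$ of $C^K(M)$ \emph{splits at $(\Lambda,R)$} if it has
the same law as
\[
\widetilde\phi+\sigma\sum_\alpha s_\alpha b_\alpha,
\]
where the $s_\alpha$ are independent standard Gaussians and
$\widetilde\phi$ is independent of them.
\end{definition}

\begin{proposition}[One source and one frequency]
\label{prop:main}
Let $g_*$ be a $C^K$ metric and let $A\geq1$. There is a constant $C$ such
that the following holds for all sufficiently large $\Lambda$. Suppose that
\eqref{eq:parameters} holds, that $\phi$ splits at $(\Lambda,R)$, and that
$H=\iota(S)$ is $A$-bounded. Then, for every source on $H$ and every
$\lambda\in[\Lambda,2\Lambda]$, the metric $g=e^{2\phi}g_*$ satisfies
\[
\Prob\Bigl(\|\phi\|_{C^K}\leq A
\ \text{ and }\ |E_\mu(\lambda)|>C\lambda^{p-1}/R\Bigr)\leq e^{-R}.
\]
The constant $C$ and the threshold for $\Lambda$ depend only on $(M,g_0)$,
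$g_*$, $S$ and $A$.
\end{proposition}

We begin by freezing all the randomness except the bumps away from $H$. Call
an index $\alpha$ \emph{far} if the $g_0$-distance from $y_\alpha$ to $H$
exceeds $\ell$. From now on $\alpha$ ranges over far indices, and
$s=(s_\alpha)$. Write
\[
\phi=\phi'+\phi_s,\qquad \phi_s:=\sigma\sum_\alpha s_\alpha b_\alpha,
\]
where $\phi'$ is independent of $s$. Outside an event of probability
$Cr^{-d}e^{-R^2/2}$, we have $|s_\alpha|\leq R$ for all $\alpha$. In that
case $\|\phi_s\|_{C^K}\leq1$, by \eqref{eq:small}.

We may therefore fix $\phi'$ with $\|\phi'\|_{C^K}\leq A+1$, and take the
$s_\alpha$ to be independent Gaussians conditioned to lie in $[-R,R]$. Put
$g':=e^{2\phi'}g_*$ and $g_s:=e^{2\phi_s}g'$. The results of
Sections \ref{sec:local} and \ref{sec:tauberian} apply to all the metrics
$g_s$, with uniform constants. Since $\phi_s$ vanishes within distance
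$\ell/2$ of $H$, the function $\psi$ does not depend on $s$, and $\phi_s=0$
on its support.

In the rest of this section, integrals and norms are taken with respect to
$g'$. Let $\omega:=e^{(d-2)\phi_s/2}$, and define
\[
G_\eta:=(-\Delta_{g'}-V_\eta)^{-1},
\qquad
V_\eta:=(\lambda^2+i\lambda\eta)e^{2\phi_s}-\frac{\Delta_{g'}\omega}\omega .
\]
The transformation law of the Laplacian under a conformal change shows that
the resolvent of $g_s$ is
\[
\cG_\eta=\omega^{-1}G_\eta\,\omega e^{2\phi_s}.
\]
Thus $G_\eta$ satisfies the bounds of Lemma \ref{lem:local-energy}, up to
constants. It is symmetric for the bilinear pairing $\int uv$.

Fix $\eta\in[R^{-1},\gamma]$, and set
\[
\psi_0:=\lambda^{(3-p)/2}\psi,
\qquad u:=G_\gamma\psi_0,
\qquad v:=G_\eta\psi_0 .
\]
Then $\cM(\gamma)=\lambda^{-1}\int u\psi_0$ and
$\cM(\eta)=\lambda^{-1}\int v\psi_0$. The resolvent identity gives
\begin{equation}
\label{eq:v-u}
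v=u+i\lambda(\eta-\gamma)G_\eta(e^{2\phi_s}u).
\end{equation}
Pairing with $\psi_0$, we obtain the decomposition of the echo
\begin{equation}
\label{eq:decomposition}f:=\cM(\eta)-\cM(\gamma)=f_0+\sum_\alpha f_\alpha,
\qquad
f_\alpha:=i(\eta-\gamma)\int_{Q_\alpha}e^{2\phi_s}uv .
\end{equation}
Here $f_0$ is the same integral taken over the union of the cells that are
not far.

\subsection{Size and influence of the bumps}
\label{subsec:influence}

Let $s^\alpha$ denote any point of the cube $\{\max_\beta|s_\beta|\leq R\}$
that differs from $s$ only in the coordinate $\alpha$.

\begin{lemma}
\label{lem:size}
For every $s$ in this cube,
\[
|f_0|\leq CR^{-3},
\qquad
|f_\alpha|\leq CrR^{-23},
\qquad
\sum_\alpha\sup_{s^\alpha}|f(s)-f(s^\alpha)|\leq Cr^{-1}R^{13}.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:outgoing}, $|u|\leq CR\rho^{-(n-1)/2}$. Hence $\|u\|\leq CR$,
and the norm of $u$ over the cells that are not far is at most
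$CR\ell^{1/2}=CR^{-9}$. On a far ball, since $n\leq d$ and $d\geq2$,
\begin{equation}
\label{eq:u-ball}
\|u\|_{B_\alpha}\leq CR\,r^{1/2}(r/\ell)^{(d-1)/2}\leq Cr^{1/2}R^{-29}.
\end{equation}
By \eqref{eq:v-u} and Lemma \ref{lem:local-energy},
\begin{equation}
\label{eq:v-bounds}
\|v\|\leq CR^4,\qquad \|v\|_{B_\alpha}\leq Cr^{1/2}R^4 .
\end{equation}
Since $|\eta-\gamma|\leq R^2$, the first two claims follow from the
Cauchy--Schwarz inequality.

For the third claim, mark with a tilde the quantities evaluated at
$s^\alpha$. The difference $W:=\widetilde V_\eta-V_\eta$ is supported in
$B_\alpha$, and
\[
|W|\leq C(\lambda^2\sigma R+1)\leq C\lambda R^2/r .
\]
We have $\widetilde v=v+\widetilde G_\eta(Wv)$. The last bound of
Lemma \ref{lem:local-energy} therefore gives
$\|\widetilde v\|_{B_\alpha}\leq CR^3\|v\|_{B_\alpha}$. Consequently,
\[
|\widetilde{\cM}(\eta)-\cM(\eta)|
=\lambda^{-1}\left|\int Wv\widetilde v\right|
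\leq Cr^{-1}R^5\|v\|_{B_\alpha}^2 .
\]
The same estimate holds with $\gamma$ and $u$ in place of $\eta$ and $v$.
The right sides involve only $s$. We sum them over $\alpha$, using the
bounded overlap and \eqref{eq:v-bounds}.
\end{proof}

\subsection{Averaging over one bump}
\label{subsec:averaging}

Let $\E_\alpha$ denote expectation in the single variable $s_\alpha$.

\begin{lemma}
\label{lem:averaging}
For every far $\alpha$ and all values of the other variables,
\[
|\E_\alpha f_\alpha|\leq C\lambda^Ce^{-cR}.
\]
\end{lemma}

\begin{proof}
Let $s_\alpha$ range over the rectangle $|\Re s_\alpha|\leq R$,
$0\leq\Im s_\alpha\leq1$. There $\Delta_{g'}\omega/\omega$ remains bounded,
while
\[
\arg\bigl((\lambda^2+i\lambda\eta)e^{2\phi_s}\bigr)
=\arctan(\eta/\lambda)+2\sigma b_\alpha\Im s_\alpha
\]
is small and positive. Hence
\begin{equation}
\label{eq:dissipative}
\Im V_\eta\geq c\lambda R^{-1}+c\lambda^2\sigma b_\alpha\Im s_\alpha,
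\qquad |V_\eta|\leq C\lambda^2,
\end{equation}
and the same holds for $V_\gamma$. It follows that $G_\eta$ and $G_\gamma$
are holomorphic in $s_\alpha$ near the rectangle, with norms at most
$CR/\lambda$. By \eqref{eq:window}, $\|\psi_0\|\leq C\lambda^{3/2}$. Thus
$f_\alpha$ is holomorphic, and $\|u\|$, $\|v\|$ and $|f_\alpha|$ are all
$O(\lambda^C)$.

Now let $\Im s_\alpha=1$. On $B(y_\alpha,2r)$ we have $\psi_0=0$, so
\[
-\Delta_{g'}u=V_\gamma u,\qquad \Im V_\gamma\geq c\lambda R/r .
\]
Test this equation against $\theta^2\overline u$, where $\theta$ is a real
Lipschitz function supported in that ball. The imaginary and real parts
give, respectively,
\[
\frac{\lambda R}r\|\theta u\|^2\leq C\|\theta\nabla u\|\,\|u\nabla\theta\|,
\qquad
\|\theta\nabla u\|\leq C\bigl(\lambda\|\theta u\|+\|u\nabla\theta\|\bigr).
\]
Since $R/r\leq\lambda$, we conclude that
$\|\theta u\|\leq C(r/R)\|u\nabla\theta\|$. Choose $\theta$ to decrease
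linearly from one to zero between the radii $t$ and $t+C_1r/R$. If $C_1$ is
a sufficiently large constant, then
\[
\|u\|_{B(y_\alpha,t)}\leq\tfrac12\|u\|_{B(y_\alpha,t+C_1r/R)},
\qquad r\leq t\leq2r-C_1r/R .
\]
Iteration gives $\|u\|_{Q_\alpha}\leq Ce^{-cR}\|u\|$. Hence
$|f_\alpha|\leq C\lambda^Ce^{-cR}$ on the top side of the rectangle.

Up to a bounded normalizing factor, $\E_\alpha f_\alpha$ is the integral of
$f_\alpha e^{-s_\alpha^2/2}$ along the bottom side. We move the contour to
the other three sides. The Gaussian factor is integrable on the top side,
uniformly in $R$, and it is $O(e^{-R^2/2})$ on the vertical sides.
\end{proof}

\subsection{Concentration}
\label{subsec:concentration}

The sum of the influences in Lemma \ref{lem:size} is large, so $f$ is not a
slowly varying function of $s$. What we use is that the product of this sum
with the size of the individual terms is small. The proof of the next lemma
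follows \cite{Chatterjee2007}.

\begin{lemma}
\label{lem:concentration}
Let $f=f_0+\sum_\alpha f_\alpha$ be a finite sum of bounded real functions
of independent random variables $s=(s_\alpha)$. Suppose that, for all $s$,
\[
|f_0|+\sum_\alpha|\E_\alpha f_\alpha|\leq\varepsilon,
\qquad |f_\alpha|\leq\beta_1,
\qquad\sum_\alpha\sup_{s^\alpha}|f(s)-f(s^\alpha)|\leq\beta_2 .
\]
Then $\Prob(|f|>\varepsilon+t)\leq2\exp(-t^2/(2\beta_1\beta_2))$ for $t>0$.
\end{lemma}

\begin{proof}
Let $\theta\geq0$. Let $\widetilde f$ and $\widetilde f_\alpha$ be the
values obtained by replacing $s_\alpha$ with an independent copy. Exchanging
the two copies does not change their joint law. Since
$|e^x-e^y|\leq\frac12|x-y|(e^x+e^y)$, we get
\[
\E\bigl[(f_\alpha-\E_\alpha f_\alpha)e^{\theta f}\bigr]
=\tfrac12\E\bigl[(f_\alpha-\widetilde f_\alpha)
(e^{\theta f}-e^{\theta\widetilde f})\bigr]
\leq\theta\beta_1\E\bigl[|f-\widetilde f|e^{\theta f}\bigr].
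\]
Summing over $\alpha$ gives
$\E[fe^{\theta f}]\leq(\varepsilon+\theta\beta_1\beta_2)\E e^{\theta f}$.
Hence $\log\E e^{\theta f}\leq\varepsilon\theta+\beta_1\beta_2\theta^2/2$.
We apply Markov's inequality with $\theta=t/(\beta_1\beta_2)$, and then
repeat the argument for $-f$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main}]
Apply Lemma \ref{lem:concentration} to the real and imaginary parts of
\eqref{eq:decomposition}. Since $R\geq(\log\Lambda)^2$,
Lemmas \ref{lem:size} and \ref{lem:averaging} allow us to take
\[
\varepsilon=CR^{-3},\qquad\beta_1\beta_2=CR^{-10}.
\]
With $t=R^{-3}$, we obtain, for each fixed $\eta\in[R^{-1},\gamma]$,
\[
\Prob\bigl(|\cM(\eta)-\cM(\gamma)|>CR^{-3}\bigr)\leq4e^{-cR^4}.
\]
By \eqref{eq:v-bounds},
$|\cM'(\eta)|=|\int e^{2\phi_s}v^2|\leq CR^8$. It therefore suffices to
consider $O(R^{13})$ values of $\eta$, spaced $R^{-11}$ apart. Thus
\eqref{eq:no-echo} holds outside an event of conditional probability
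$CR^{13}e^{-cR^4}$, and Proposition \ref{prop:tauberian} applies. Adding the
probability that some $|s_\alpha|$ exceeds $R$, we obtain the bound
$e^{-R}$ for large $\Lambda$.
\end{proof}

\subsection{Passage to all sources and all frequencies}
\label{subsec:all}

It remains to check that admissible functions split, and to take a union
bound. For the latter we use two deterministic facts.

First, $N_\mu$ is monotone. An estimate
$E_\mu(\lambda)=O(\lambda^{p-1}/R)$ on a $\Lambda^{-1}$-net of
$[\Lambda,2\Lambda]$ that contains the endpoints therefore extends to the
whole interval.

Second, let $\mu$ and $\mu'$ be sources of the same type, given by
$A$-bounded embeddings with $\|\iota-\iota'\|_{C^1}\leq\Lambda^{-3d-5}$. If
$\kappa=1$, let their normals point to the same side. Then
\[
|\mu(e_j)-\mu'(e_j)|\leq C\Lambda^{-3d-5}\|e_j\|_{C^2}.
\]
We have $\|e_j\|_{C^2}\leq C(1+\lambda_j)^{d+2}$, and only $O(\Lambda^d)$
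frequencies lie below $2\Lambda$. Hence
\begin{equation}
\label{eq:continuity}
|E_\mu(\lambda)-E_{\mu'}(\lambda)|\leq C\Lambda^{-1},
\qquad\lambda\leq2\Lambda .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\Lambda=2^l$ and $R=\Lambda^\delta$. Since $m\geq K$, condition
\eqref{eq:parameters} holds for large $l$. Let $\mathcal H$ be the
Cameron--Martin space of $\phi$, and put $h_\alpha:=\sigma b_\alpha$, where
$\alpha$ now ranges over all indices. Since $m\geq d+2$,
\[
\sum_\alpha\|h_\alpha\|_{\mathcal H}^2\leq C\sigma^2r^{-d-2m}
\leq C\Lambda^{-2}R^{2+240m}\leq1
\]
for large $l$. Let $\mathcal H_0\subset\mathcal H$ be the span of the
$h_\alpha$. Then $\phi$ is the sum of a standard Gaussian vector in
$\mathcal H_0$ and an independent random function. The operator
$\mathrm{Id}-\sum h_\alpha\otimes h_\alpha$ on $\mathcal H_0$ is
nonnegative. The standard Gaussian vector therefore has the law of
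$\sum s_\alpha h_\alpha$ plus an independent Gaussian vector. Thus $\phi$
splits at $(\Lambda,R)$.

Fix an integer $k'\geq K$ with $d(3d+5)/(k'-1)<\delta/2$. For given $S$ and
$A$, let $\mathcal F$ be the set of $A$-bounded embeddings of $S$ with
$\|\iota\|_{C^{k'}}\leq A$. By the entropy bound of Kolmogorov and
Tikhomirov \cite{KT1961}, a bounded set of $C^{k'}$ maps on a manifold of
dimension at most $d$ contains an $\varepsilon$-net for the $C^1$ norm with
at most $\exp(C\varepsilon^{-d/(k'-1)})$ elements. Hence $\mathcal F$
contains a $\Lambda^{-3d-5}$-net with at most $\exp(CR^{1/2})$ elements.

Apply Proposition \ref{prop:main} to every source on every member of this
net, and to $O(\Lambda^2)$ frequencies. The sum of the exceptional
probabilities is at most $C\Lambda^2\exp(CR^{1/2}-R)$, which is summable in
$l$. By the Borel--Cantelli lemma, monotonicity and \eqref{eq:continuity},
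almost surely on the event $\{\|\phi\|_{C^K}\leq A\}$,
\begin{equation}
\label{eq:all-sources}
E_\mu(\lambda)=O\bigl(\lambda^{p-1-\delta}\bigr)
\end{equation}
uniformly over the sources on members of $\mathcal F$.

There are countably many diffeomorphism types of closed manifolds $S$. For
each sample $\phi$ and each smooth embedding, all the bounds above hold for
some integer $A$. Thus, almost surely, \eqref{eq:all-sources} holds for all
smooth $H$. This proves (ii). Taking $S$ to be a point gives (i).

For (iii), let $\mu$ be the source with $\kappa=1$ on $\partial\Omega$, with
the outward normal. Green's formula gives
$\mu(e_j)=-\lambda_j^2\int_\Omega e_j\,dV_g$. By Parseval's identity,
\eqref{eq:all-sources} with $p=3$, and partial summation,
\[
\vol(\Omega)-N_\Omega(\lambda)=\int_{(\lambda,\infty)}t^{-4}\,dN_\mu(t)
=\frac{\vol(\partial\Omega)}{\pi\lambda}
+O\bigl(\lambda^{-2-\delta}\bigr).\qedhere
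\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:individual}]
The Weyl law follows by integrating (i) over $M$. The period bound and the
case $q=\infty$ follow by estimating the jumps of the sums in (ii) and (i).
For the remaining $q$, interpolate with Sogge's estimate
$\|e_j\|_{L^{q_c}}=O(\lambda_j^{1/q_c})$ \cite{Sogge1988}, which holds for
$C^{1,1}$ metrics by a theorem of Smith \cite{Smith2006}.
\end{proof}

\section{Kuznecov bounds in the smooth case}
\label{sec:smooth}

Proposition \ref{prop:main} allows $R$ to grow more slowly than every power
of $\Lambda$. The bumps then have height $\Lambda^{-1+o(1)}$ and radius
$\Lambda^{-o(1)}$, so they are small in every $C^k$ norm. This is all that
is needed to work with smooth metrics.

\begin{proof}[Proof of Theorem \ref{thm:smooth}]
Set
\[
\Lambda_l:=2^l,\qquad
R_l:=\max\{(\log\Lambda_l)^2,\ \Xi(2\Lambda_l)\}=\Lambda_l^{o(1)}.
\]
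There is $l_0$ such that \eqref{eq:parameters} holds for $l\geq l_0$. Let
$\sigma_l$ and $b_{l,\alpha}$ be the corresponding heights and bumps from
Subsection \ref{subsec:bumps}. With independent standard Gaussians
$s_{l,\alpha}$, define
\[
\phi:=\sum_{l\geq l_0}\sigma_l\sum_\alpha s_{l,\alpha}b_{l,\alpha}.
\]
Almost surely, $\max_\alpha|s_{l,\alpha}|\leq R_l$ for all large $l$. The
$C^k$ norm of the $l$th term is then at most
$C_k2^{-l}R_l^{2+80(k+1)}$, which is summable for every $k$. Thus $\phi$ is
a centered Gaussian element of $C^\infty(M)$. By construction, it splits at
each $(\Lambda_l,R_l)$.

Apply Proposition \ref{prop:main} to the sources on $H$ and on
$\partial\Omega$, and to the points of a $\Lambda_l^{-3d-5}$-net of $M$, at
$O(\Lambda_l^2)$ frequencies. There are $O(\Lambda_l^C)$ events in all, each
of probability at most $\exp(-(\log\Lambda_l)^2)$. As in
Subsection \ref{subsec:all}, it follows that almost surely
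\[
E_\mu(\lambda)=O\bigl(\lambda^{p-1}/\Xi(\lambda)\bigr)
\]
for the two fixed sources and uniformly over all points. This gives the
analogues of (i) and (ii). Since $\Xi$ is nondecreasing, partial summation
gives the analogue of (iii).
\end{proof}

\begin{thebibliography}{EKYY13}

\bibitem[Ava56]{Avakumovic1956}
V.~G. Avakumovi\'c.
\newblock \"Uber die {E}igenfunktionen auf geschlossenen {R}iemannschen
{M}annigfaltigkeiten.
\newblock {\em Mathematische Zeitschrift}, 65:327--344, 1956.

\bibitem[B\'er77]{Berard1977}
P.~H. B\'erard.
\newblock On the wave equation on a compact {R}iemannian manifold without
conjugate points.
\newblock {\em Mathematische Zeitschrift}, 155:249--276, 1977.

\bibitem[Bog98]{Bogachev1998}
V.~I. Bogachev.
\newblock {\em Gaussian Measures}.
\newblock American Mathematical Society, Providence, RI, 1998.

\bibitem[CFS84]{CFS1984}
F.~Constantinescu, J.~Fr\"ohlich, and T.~Spencer.
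\newblock Analyticity of the density of states and replica method for random
{S}chr\"odinger operators on a lattice.
\newblock {\em Journal of Statistical Physics}, 34:571--596, 1984.

\bibitem[CG22]{CG2022}
Y.~Canzani and J.~Galkowski.
\newblock Logarithmic improvements in the {W}eyl law and exponential bounds
on the number of closed geodesics are predominant.
\newblock arXiv:2204.11921, 2022.

\bibitem[CG23]{CG2023}
Y.~Canzani and J.~Galkowski.
\newblock Weyl remainders: an application of geodesic beams.
\newblock {\em Inventiones Mathematicae}, 232:1195--1272, 2023.

\bibitem[Cha07]{Chatterjee2007}
S.~Chatterjee.
\newblock Stein's method for concentration inequalities.
\newblock {\em Probability Theory and Related Fields}, 138:305--321, 2007.

\bibitem[CJW14]{CJW2014}
Y.~Canzani, D.~Jakobson, and I.~Wigman.
\newblock Scalar curvature and {$Q$}-curvature of random metrics.
\newblock {\em Journal of Geometric Analysis}, 24:1982--2019, 2014.

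\bibitem[CT73]{CT1973}
J.~M. Combes and L.~Thomas.
\newblock Asymptotic behaviour of eigenfunctions for multiparticle
{S}chr\"odinger operators.
\newblock {\em Communications in Mathematical Physics}, 34:251--270, 1973.

\bibitem[DG75]{DG1975}
J.~J. Duistermaat and V.~W. Guillemin.
\newblock The spectrum of positive elliptic operators and periodic
bicharacteristics.
\newblock {\em Inventiones Mathematicae}, 29:39--79, 1975.

\bibitem[EKYY13]{EKYY2013}
L.~Erd\H{o}s, A.~Knowles, H.-T. Yau, and J.~Yin.
\newblock The local semicircle law for a general class of random matrices.
\newblock {\em Electronic Journal of Probability}, 18, no.~59, 2013.

\bibitem[H\"or68]{Hormander1968}
L.~H\"ormander.
\newblock The spectral function of an elliptic operator.
\newblock {\em Acta Mathematica}, 121:193--218, 1968.

\bibitem[H\"or85]{Hormander1985}
L.~H\"ormander.
\newblock {\em The Analysis of Linear Partial Differential Operators III}.
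\newblock Springer-Verlag, Berlin, 1985.

\bibitem[HSY92]{HSY1992}
B.~R. Hunt, T.~Sauer, and J.~A. Yorke.
\newblock Prevalence: a translation-invariant ``almost every'' on
infinite-dimensional spaces.
\newblock {\em Bulletin of the American Mathematical Society}, 27:217--238,
1992.

\bibitem[HX26]{HuXi2026}
X.~Hu and Y.~Xi.
\newblock Kuznecov formulas for domains with fractal boundary.
\newblock arXiv:2610.08487, 2026.

\bibitem[IS95]{IS1995}
H.~Iwaniec and P.~Sarnak.
\newblock {$L^\infty$} norms of eigenfunctions of arithmetic surfaces.
\newblock {\em Annals of Mathematics}, 141:301--320, 1995.

\bibitem[IV24]{IV2024}
M.~Ingremeau and M.~Vogel.
\newblock Improved {$L^\infty$} bounds for eigenfunctions under random
perturbations in negative curvature.
\newblock Preprint, 2024.

\bibitem[KT61]{KT1961}
A.~N. Kolmogorov and V.~M. Tikhomirov.
\newblock {$\varepsilon$}-entropy and {$\varepsilon$}-capacity of sets in
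functional spaces.
\newblock {\em American Mathematical Society Translations (2)}, 17:277--364,
1961.

\bibitem[KWX25]{KWX2025}
V.~Kaloshin, E.~L. Wyman, and Y.~Xi.
\newblock Kuznecov remainders and generic metrics.
\newblock Preprint, 2025.

\bibitem[Llo69]{Lloyd1969}
P.~Lloyd.
\newblock Exactly solvable model of electronic states in a three-dimensional
disordered {H}amiltonian: non-existence of localized states.
\newblock {\em Journal of Physics C}, 2:1717--1725, 1969.

\bibitem[Ple63]{Pleijel1963}
\AA.~Pleijel.
\newblock On a theorem by {P}.~{M}alliavin.
\newblock {\em Israel Journal of Mathematics}, 1:166--168, 1963.

\bibitem[Rez15]{Reznikov2015}
A.~Reznikov.
\newblock A uniform bound for geodesic periods of eigenfunctions on
hyperbolic surfaces.
\newblock {\em Forum Mathematicum}, 27:1569--1590, 2015.

\bibitem[Saf01]{Safarov2001}
Yu.~Safarov.
\newblock Fourier {T}auberian theorems and applications.
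\newblock {\em Journal of Functional Analysis}, 185:111--128, 2001.

\bibitem[Smi06]{Smith2006}
H.~F. Smith.
\newblock Spectral cluster estimates for {$C^{1,1}$} coefficients.
\newblock {\em American Journal of Mathematics}, 128:1069--1103, 2006.

\bibitem[Sog88]{Sogge1988}
C.~D. Sogge.
\newblock Concerning the {$L^p$} norm of spectral clusters for second-order
elliptic operators on compact manifolds.
\newblock {\em Journal of Functional Analysis}, 77:123--138, 1988.

\bibitem[Sog16]{Sogge2016}
C.~D. Sogge.
\newblock Localized {$L^p$}-estimates of eigenfunctions: a note on an
article of {H}ezari and {R}ivi\`ere.
\newblock {\em Advances in Mathematics}, 289:384--396, 2016.

\bibitem[SXZ17]{SXZ2017}
C.~D. Sogge, Y.~Xi, and C.~Zhang.
\newblock Geodesic period integrals of eigenfunctions on {R}iemannian
surfaces and the {G}auss--{B}onnet theorem.
\newblock {\em Cambridge Journal of Mathematics}, 5:123--151, 2017.

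\bibitem[SZ02]{SZ2002}
C.~D. Sogge and S.~Zelditch.
\newblock Riemannian manifolds with maximal eigenfunction growth.
\newblock {\em Duke Mathematical Journal}, 114:387--437, 2002.

\bibitem[Vol90]{Volovoy1990}
A.~V. Volovoy.
\newblock Improved two-term asymptotics for the eigenvalue distribution
function of an elliptic operator on a compact manifold.
\newblock {\em Communications in Partial Differential Equations},
15:1509--1563, 1990.

\bibitem[WX23]{WymanXi2023}
E.~L. Wyman and Y.~Xi.
\newblock A two term {K}uznecov sum formula.
\newblock {\em Communications in Mathematical Physics}, 401:1127--1162, 2023.

\bibitem[Zel92]{Zelditch1992}
S.~Zelditch.
\newblock Kuznecov sum formulae and {S}zeg{\H{o}} limit formulae on
manifolds.
\newblock {\em Communications in Partial Differential Equations},
17:221--260, 1992.

\end{thebibliography}
\end{document}
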